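\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lan}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Optimal rates for particle approximations of the Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare stochastic systems of $n$ particles with $n$ independent copies of the nonlinear diffusion associated with the spatially homogeneous Landau equation. For every potential $\gamma\in[-3,1]$, the Coulomb one included, we show that the distance between the trajectories is of exact order $n^{-1/2}$ in every $L^p$. This holds for Kac's conservative system without cutoff. It also holds for the system introduced by Fournier, with a small cutoff if $\gamma<-2$ and a truncated distance if $\gamma>0$. For general smooth degenerate coefficients and an initial law with a moment of order $q$, we show that the mean square error is $O(n^{-1+2/q})$, and that this exponent is optimal.
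\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The equation}
Given a field $a$ of nonnegative symmetric $d\times d$ matrices on $\R^d$, we look at the equation
\begin{equation}\label{eq}
\partial_tf_t(x)=\frac12\dv\int_{\R^d}a(x-y)\big[f_t(y)\nabla f_t(x)-f_t(x)\nabla f_t(y)\big]dy
\end{equation}
for probability densities $f_t$. The homogeneous Landau equation is the case $d=3$,
\begin{equation}\label{landau}
a(z)=|z|^\gamma(|z|^2I-z\otimes z),\qquad b(z):=\dv a(z)=-2|z|^\gamma z,\qquad\gamma\in[-3,1].
\end{equation}
The potential is hard if $\gamma>0$, Maxwellian if $\gamma=0$ and soft if $\gamma<0$. The Coulomb case $\gamma=-3$ is the one that describes plasmas.

\subsection{Notation}
We write $\lan x=(1+|x|^2)^{1/2}$, $|A|$ for the operator norm of a matrix, $\|A\|$ for its Hilbert--Schmidt norm, and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. The set of laws with a finite moment of order $q$ is $\cP_q$. For a function $g$ and a measure $m$, we put $g(x,m)=\int g(x-y)m(dy)$, and $a^{1/2}(x,m)$ is the nonnegative square root of $a(x,m)$. A weak solution of \eqref{eq} is a weakly continuous family such that, for $\varphi\in C^2_c$,
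\[
\frac d{dt}\int\varphi f_t=\int\Big[\frac12a(x,f_t):\nabla^2\varphi(x)+b(x,f_t)\cdot\nabla\varphi(x)\Big]f_t(dx).
\]
Given points $X^i_t$ and $Y^i_t$, $i=1,\dots,n$, we denote by $\mu_t$ and $\nu_t$ their respective empirical measures, and we set $X^{ik}=X^i-X^k$, $Y^{ik}=Y^i-Y^k$.

\subsection{Known results}
Let the $X_0^i$ be i.i.d.\ with law $f_0$ and let the $B^i$ be independent Brownian motions. Fournier \cite{F} introduced the independent nonlinear processes
\begin{equation}\label{Y}
Y^i_t=X_0^i+\int_0^ta^{1/2}(Y^i_s,f_s)dB^i_s+\int_0^tb(Y^i_s,f_s)ds,\qquad f_t=\mathrm{Law}(Y^i_t),
\end{equation}
and the particle system
\begin{equation}\label{N}\tag{N}
X^i_t=X_0^i+\int_0^ta^{1/2}(X^i_s,\mu_s)dB^i_s+\int_0^tb(X^i_s,\mu_s)ds .
\end{equation}
Improving on \cite{FGM}, he proved that $\E[\sup_{[0,T]}|X^1-Y^1|^2]\le Cn^{-1/2}$ when $b$ is Lipschitz continuous, $a$ has bounded second derivatives and $f_0\in\cP_4$. He obtained $C/n$ under a nondegeneracy condition, and suggested in \cite[Section 4]{F} that the bound $C/n$ might persist for \eqref{landau} with $\gamma\in(-2,0]$.

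For a mollified version of \eqref{N}, Fournier and Hauray \cite{FH} bounded the expected squared Wasserstein distance $\E[W_2^2(\mu_t,f_t)]$ by $C(n^{-\alpha}+n^{-1/2})$, with $\alpha<(2+2\gamma)/3$, when $\gamma\in(-1,0)$. When $\gamma\in(-2,-1]$ they proved convergence without a rate. Entropy estimates for $\gamma=0$ are found in \cite{CFGJW}.

Kac's conservative system, recalled below, was studied by Carrapatoso \cite{C} for $\gamma=0$ (see also \cite{FLW}), and by Fournier and Guillin \cite{FG2} for $\gamma\in[0,1]$, with a rate close to $n^{-1/3}$ for $W_2^2$. Convergence without a rate, down to $\gamma=-3$, is due to Feng and Wang \cite{FW1} and to Tabary \cite{T}. The closest result to ours is the recent one of Feng and Wang \cite{FW2} for $\gamma=-3$. They assume a Gaussian bound on $f_0$ and polynomial bounds on two derivatives of $\log f_0$, and show that the normalized relative entropy at time $t$ is at most $Cn^{-1}e^{Ct\sqrt{\log n}}$. This gives the rate $n^{-1/2}e^{Ct\sqrt{\log n}}$ for the marginals in total variation.

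\subsection{The particle systems}\label{sys}
Consider \eqref{landau}. For $\gamma<0$, fix a smooth positive function $\vartheta$ on $\R_+$, constant near $0$ and equal to $r^\gamma$ for $r\ge1$, and put $\kappa_\e(r)=\e^\gamma\vartheta(r/\e)$. If $\e=0$ or $\gamma\ge0$, put $\kappa_\e(r)=r^\gamma$. Define
\[
\sigma_\e(z)v=\kappa_\e(|z|)^{1/2}z\times v,\quad a_\e=\sigma_\e\sigma_\e^*=\kappa_\e(|z|)(|z|^2I-z\otimes z),\quad b_\e=\dv a_\e=-2\kappa_\e(|z|)z,
\]
all set to $0$ at $z=0$. In the Landau case, \eqref{N} is understood with $a_\e,b_\e$, while \eqref{Y} always involves $a,b$. Kac's system is
\begin{equation}\label{K}\tag{K}
X^i_t=X_0^i+\frac1{\sqrt n}\sum_{k\ne i}\int_0^t\sigma_\e(X^{ik}_s)dW^{ik}_s+\int_0^tb_\e(X^i_s,\mu_s)ds,
\end{equation}
where the $W^{ik}=W^{ki}$, $i<k$, are independent Brownian motions. The energy $\sum_i|X^i|^2$ is constant for \eqref{K} and is a local martingale for \eqref{N}.

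If $\e>0$ or $\gamma\ge0$, the coefficients are locally Lipschitz continuous (Lemma \ref{mat}-(iii)), so both systems have a unique global strong solution. If $\e=0>\gamma$ we do not discuss existence (see \cite{CG} for the master equation of \eqref{K}), and a solution means any weak solution on $[0,T]$. The filtration $(\cF_t)$ satisfies the usual conditions.

We still have to say which $B^i$ are used in \eqref{Y} in the case of \eqref{K}. The martingale part $\mathcal M$ of $X\in\R^{3n}$ has bracket $(\mathbf D-\mathbf N)dt$. Here $\mathbf D$ is block diagonal with blocks $a_\e(X^i,\mu)$, and $\mathbf N$ has blocks $a_\e(X^{ik})/n$. When $\mathbf D$ is invertible, set
\[
\mathbf Q=\mathbf D^{-1/2}\mathbf N\mathbf D^{-1/2}\le I,\qquad\mathbf S=\mathbf D^{1/2}(I-\mathbf Q)^{1/2},
\]
and otherwise set $\mathbf S=(\mathbf D-\mathbf N)^{1/2}$. Then $\mathbf S\mathbf S^*=\mathbf D-\mathbf N$. With $\mathbf S^+$ the pseudo-inverse and $B'$ an independent Brownian motion, $dB=\mathbf S^+d\mathcal M+(I-\mathbf S^+\mathbf S)dB'$ defines a $3n$-dimensional Brownian motion $B=(B^i)$, and $d\mathcal M=\mathbf S\,dB$.

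\subsection{Main results}
We first determine the rate in the setting of \cite[Theorem 3]{F}, with no ellipticity assumption.

\begin{thm}\label{smooth}
Let $b$ be Lipschitz continuous, let $a$ be $C^2$ with bounded second derivatives, and let $f_0\in\cP_q$ with $q\ge2$. Put $e_n=\E[\sup_{[0,T]}|X^1-Y^1|^2]$, where $X$ solves \eqref{N}.

(i) We have $e_n\le Cn^{-1+2/q}$. If $a$ is bounded, then $e_n\le C/n$.

(ii) For each $q\geq 2$ there are such data, with $d=2$ and $b=\dv a$, for which $\limsup n^\beta e_n=\infty$ for all $\beta>1-2/q$.
\end{thm}

So the bound $C/n$ is false in that generality. Our main result is that it is true for the Landau equation, for all potentials. We consider a weak solution on $[0,T]$ such that
\begin{itemize}
\item[(A1)] $\sup_{t,y}\lan y^qf_t(y)<\infty$ for every $q$;
\item[(A2)] if $\gamma<-2$, $f_t$ is Lipschitz continuous, uniformly in $t$;
\item[(A3)] if $\gamma>0$, $\sup_t\int e^{|y|^\alpha}f_t(y)dy<\infty$ for some $\alpha>\gamma$.
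\end{itemize}
By \cite[Theorem 1.2 and Section 2]{GS}, such a solution exists for every $T$ if $f_0$ is bounded by a Maxwellian and, when $\gamma<-2$, is regular enough. For instance $e^{\beta|y|^2}f_0\in H^4$ for some $\beta>0$ suffices \cite{HST}. The assumptions of \cite{FW2} also imply (A1) and (A2), see Proposition 1.6 there.

\begin{thm}\label{main}
Let $\gamma\in[-3,1]$, assume (A1)--(A3) and fix $c_0\in(0,1/2)$. For $n\ge2$ and $\e\in[0,n^{-3/10}]$, let $X$ solve \eqref{K} or \eqref{N}. In the case of \eqref{N} with $\gamma<-2$, assume also that $\e^{\gamma+2}\le n^{1-c_0}$. Put $\mathcal E_i=\sup_{[0,T]}|X^i-Y^i|$.

(i) For every $p\ge1$ there is $C$, independent of $n$ and $\e$, such that
\[
\frac1n\sum_{i=1}^n\E[\mathcal E_i^p]\le Cn^{-p/2}.
\]
In the case of \eqref{N} with $\gamma>0$, $\mathcal E_i$ is to be replaced by $\min(1,\mathcal E_i)$.

(ii) There is $c>0$ such that $\frac1n\sum_i\E[\min(1,\mathcal E_i)]\ge cn^{-1/2}$ for all large $n$.
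\end{thm}

When $\e>0$ or $\gamma\ge0$, the pairs $(X^i,Y^i)$ are exchangeable, so these averages equal their first term.

\subsection{Conclusion}
Theorem \ref{main} confirms the dependence on $n$ suggested in \cite{F}, and extends it to the whole range of $\gamma$ and to Kac's system. For \eqref{K}, and for \eqref{N} with $\gamma\le0$, it implies that for all Lipschitz continuous $\varphi$,
\[
\sup_{[0,T]}\E\Big|\int\varphi\,d\mu_t-\int\varphi f_t\Big|\le C\,\mathrm{Lip}(\varphi)\,n^{-1/2}.
\]
Together with \cite{FG1}, it also gives $\sup_{[0,T]}\E[W_2^2(\mu_t,f_t)]\le Cn^{-1/2}$, the rate expected in \cite{FH}.

Compared with \cite{FW2}, we control whole trajectories, the factor $e^{C\sqrt{\log n}}$ disappears, and no lower bound on $f_0$ is needed. On the other hand, we obtain neither entropy estimates nor uniformity in time, and we ask more of $f_0$ than \cite{FH} does. We do not treat time discretization, and we do not prove that the cutoff in \eqref{N} is necessary when $\gamma<-2$.

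\subsection{Plan of the paper}
Theorem \ref{smooth} is proved in Section \ref{s2}. Section \ref{s3} contains estimates on the independent processes $Y^i$. Section \ref{s4} deals with interactions at distances larger than $n^{-3/10}$, and Section \ref{s5}, the core of the paper, with shorter distances. We conclude in Section \ref{s6}. Two general lemmas are given in the appendix.

Several tools are borrowed. Comparing with independent particles until the largest deviation reaches a threshold is in the spirit of \cite{HJ,LP}, and discrete density bounds were used for the Landau equation in \cite{FH}. The use of Calder\'on--Zygmund theory for blobs comes from vortex methods \cite{BM}. The dispersion of a cluster is a standard tool for Keller--Segel particles \cite{FJ}. Conditioning on a slightly earlier time, as in Lemma \ref{delay}, is familiar from regularization by noise \cite{L}.

\section{Smooth coefficients}\label{s2}

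\begin{lem}\label{sq}
Let $\alpha,\alpha_1,\dots,\alpha_m$ be i.i.d.\ nonnegative symmetric $d\times d$ matrices with mean $A$, and let $\bar\alpha=\frac1m\sum_k\alpha_k$. For all $R>0$,
\[
\E\|\bar\alpha^{1/2}-A^{1/2}\|^2\le C_d\big(R/m+\E[|\alpha|\one_{|\alpha|>R}]\big).
\]
\end{lem}

\begin{proof}
By Lemma \ref{mat}-(ii), replacing $\alpha$ by $\alpha\one_{|\alpha|\le R}$ in $\bar\alpha$ and in $A$ costs at most the second term. So assume $|\alpha|\le R$, and put $H=\bar\alpha^{1/2}-A^{1/2}$. Let $v$ be a unit eigenvector of $A$, with eigenvalue $\lambda$. If $\lambda=0$, then $\alpha v=0$ a.s., so $Hv=0$. Otherwise, $(\bar\alpha-A)v=(\bar\alpha^{1/2}+\sqrt\lambda)Hv$, whence
\[
\E|Hv|^2\le\frac{\E|(\bar\alpha-A)v|^2}\lambda\le\frac{\E|\alpha v|^2}{m\lambda}\le\frac{R\,\E[v\cdot\alpha v]}{m\lambda}=\frac Rm .
\]
We sum over an orthonormal basis of eigenvectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
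\emph{Point (i).} It is shown in \cite[Lemma 9 and proof of Theorem 3]{F} that $\sup_{[0,T]}\E|Y^1_t|^q<\infty$ and, using only $f_0\in\cP_2$, that
\[
e_n\le C\int_0^T\E\Big[|a^{1/2}(Y^1_t,\nu_t)-a^{1/2}(Y^1_t,f_t)|^2+|b(Y^1_t,\nu_t)-b(Y^1_t,f_t)|^2\Big]dt.
\]
Computing a variance given $Y^1_t$, we see that the second term is $O(1/n)$. In the first one, replacing $a(Y^1_t,\nu_t)$ by $\frac1{n-1}\sum_{k\ge2}a(Y^{1k}_t)$ costs $O(1/n)$ by Lemma \ref{mat}-(ii). Since $|a(z)|\le C\lan z^2$, Lemma \ref{sq}, applied given $Y^1_t$, yields the bound $C(R/n+R^{1-q/2})$ for $R\geq 1$. We take $R=n^{2/q}$, or $R=1+\sup|a|$ if $a$ is bounded.

\emph{Point (ii).} Let $g(r)=\min(r,0)^4/(1+r^2)$, and let $a(z)$ be diagonal with entries $0$ and $g(z_1)$, so that $b=0$. For $j\ge2$, let $n_j=2^{j!}$ and $R_j=(n_j/j^2)^{1/q}$. Let $f_0$ give mass $1/n_j$ to $(R_j,0)$ and the remaining mass to the origin. Then $f_0\in\cP_q$, and first coordinates do not move.

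Take $n=n_{j+1}$ with $j$ large. With probability at least $n_j^{-1}(1-2/n)^{n-1}\ge c/n_j$, we have $X_0^1=(R_j,0)$ and no particle lies further to the right. On this event $X^1$ is constant, whereas the second coordinate of $Y^1$ is a Brownian motion with variance rate at least $g(R_j-R_{j+1})/n\ge cR_{j+1}^2/n$. Hence $e_n\ge cR_{j+1}^2/(nn_j)=n^{-1+2/q-o(1)}$.
\end{proof}

\section{Ellipticity and sampling estimates}\label{s3}

\subsection{Preliminaries}
From now on the assumptions of Theorem \ref{main} are in force and $n$ is large. We set
\[
\eta=n^{-0.3},\qquad\ell=n^{-0.45},\qquad\zeta=n^{-0.51},\qquad h=T/\lceil n^{0.04}\rceil,
\]
and we call the intervals $W_j=[jh,(j+1)h]\subset[0,T]$ \emph{windows}.

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(n^{-q})$ for every $q$. As in random matrix theory \cite{EKY}, we write $\xi\prec\xi'$ if, for each $\theta>0$, $|\xi|\le n^\theta\xi'$ w.o.p. Such bounds are always uniform in the deterministic parameters (indices, times, scales), so we may use them for polynomially many values at once.

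If $r$ is deterministic and $\|\xi\|_p\le C_pr$ for all $p$, then $\xi\prec r$. Conversely, if $\xi\prec r$ with $r\ge n^{-C}$, and if each moment of $\xi$ is polynomially bounded in $n$, then $\|\xi\|_p\le C_{p,\theta}n^\theta r$. By the Dubins--Schwarz theorem, a continuous local martingale $M$ started from $0$ satisfies
\begin{equation}\label{mart}
|M_t|\prec\lan M_t^{1/2}+n^{-2}\quad\text{simultaneously for all $t$ such that }\lan M_t\le n^C .
\end{equation}
Here $\lan M$ is the trace of the bracket.

For $r\in[0,1]$ and $z\neq 0$ we have
\begin{equation}\label{coef}
|\nabla^ja_r(z)|\le C(r+|z|)^{\gamma+2-j},\quad|\nabla^kb_r(z)|\le C(r+|z|)^{\gamma+1-k},\quad|\nabla\sigma_r(z)|\le C(r+|z|)^{\gamma/2}
\end{equation}
for $j\le2$ and $k\le1$. Also $|a_r(z)|\le C|z|^{-1}$ and $|b_r(z)|\le C|z|^{-2}$ when $|z|\le1$. The functions $a_r-a$ and $b_r-b$ vanish for $|z|\ge r$, and the latter is odd. Using (A1), and (A2) if $\gamma<-2$, we get
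\begin{equation}\label{bias}
|a_r(x,f_t)-a(x,f_t)|+|b_r(x,f_t)-b(x,f_t)|\le Cr^2 .
\end{equation}
Next, $a(\cdot,f_t)$ with two derivatives and $b(\cdot,f_t)$ with one derivative are bounded by $C\lan x^3$. When $\gamma=-3$, one checks this by putting one derivative on $f_t$ in the part $|z|\le1$ of the convolution. The same argument shows that $|\nabla b_\eta(x,f_t)|\le C$ when $\gamma=-3$.

The first inequality in the next lemma is classical \cite{DV}. The second one will make logarithms of distances increase on average.

\begin{lem}\label{ell}
Let $E_\lambda(x,e)=\{y:|y|\le\lambda,\ |e\cdot(x-y)|\ge1/\lambda\}$. Let $m$ be a measure with $m(E_\lambda(x,e))\ge1/4$ for all unit vectors $e$. For $r\in[0,1]$, the matrix $\Gamma=a_r(x,m)$ satisfies
\[
\Gamma\ge c_\lambda\lan x^{-3}I,\qquad\Tr\Gamma-2|\Gamma|\ge c_\lambda\lan x^{-3}.
\]
\end{lem}

\begin{proof}
Let $G=\int\kappa_r(|x-y|)(x-y)\otimes(x-y)\,m(dy)$. Its smallest eigenvalue $g$ is at least $c_\lambda\lan x^{-3}$. As $\Gamma=(\Tr G)I-G$, we have $\Gamma\ge2gI$ and $\Tr\Gamma-2|\Gamma|=2g$.
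\end{proof}

By (A1), there is $\lambda_0$ such that $f_t(E_{\lambda_0}(x,e))\ge3/4$ for all $t,x,e$. Hence the coefficients of \eqref{Y} are locally Lipschitz continuous, and pathwise uniqueness holds. The superposition principle \cite{Tr} provides a weak solution with marginals $f_t$, and it is strong by the Yamada--Watanabe theorem. By (A1) and the Burkholder--Davis--Gundy (BDG) inequality, $\sup_{[0,T]}|Y^i|$ has moments of all orders, and for $u\ge n^{-C}$,
\begin{equation}\label{modY}
\max_i\sup_{[0,T]}|Y^i|\prec1,\qquad\max_i\sup_{|t-s|\le u}|Y^i_t-Y^i_s|\prec\sqrt u .
\end{equation}

\subsection{The independent particles}

\begin{lem}\label{good}
We have $\sup_{t,x}\#\{k:|Y^k_t-x|\le r\}\prec1+nr^3$. There is $C_0$ such that w.o.p., for all $t\le T$, all $x$ and all unit vectors $e$,
\begin{itemize}
\item[(a)] $\max_k|Y^k_t|\le n$, $\ \frac1n\sum_k\lan{Y^k_t}^9\le C_0$ and $\frac1n\sum_k\lan{Y^k_t}^9\one_{|Y^k_t-x|\le\eta}\le C_0\eta^3$;
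\item[(b)] $\nu_t(E_{C_0}(x,e))\ge1/2$;
\item[(c)] $\max_i|\nabla b_\eta(Y^i_t,\nu_t)|\le C_0$ if $\gamma=-3$.
\end{itemize}
For each integer $K\geq 3$, with probability at least $1-C_Kn^{3-K/5}$, for all $t\le T$,
\begin{itemize}
\item[(d)] no ball of radius $n^{-2/5}$ contains $K$ of the points $Y^k_t$.
\end{itemize}
\end{lem}

\begin{proof}
Bernstein's inequality gives
\[
\Big|\int g\,d\nu_t-\int gf_t\Big|\prec n^{-1/2}\|g\|_{L^2(f_t)}+n^{-1}\|g\|_{L^\infty}+n^{-1}.
\]
Suppose that $g$ is $n^C$-Lipschitz continuous, in its variable and in a parameter $(x,e)$ with $|x|\le2n$. By \eqref{modY} and a union bound over a fine grid, the estimate then holds simultaneously for all $t,x,e$. Larger values of $x$ are trivial by \eqref{modY}.

For the counting bound, we may assume $r\ge n^{-1/3}$, and we take a smoothed indicator of $B(x,r)$. For (a), we take $\min(\lan y^9,n^{0.01})$ and its product with a smoothed indicator of $B(x,\eta)$; in the latter case the error is $\prec n^{-0.95}\ll\eta^3$. For (b), we take $g$ between the indicators of $E_{\lambda_0}(x,e)$ and $E_{2\lambda_0}(x,e)$. For (c), we take $g=\nabla b_\eta(x-\cdot)$, and the error is $\prec n^{-1/2}\eta^{-3/2}=n^{-0.05}$.

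At a fixed time, the probability that some $K$ points lie within $3n^{-2/5}$ of one of them is at most $C_Kn^Kn^{-6(K-1)/5}$. Summing over the times in $n^{-1}\mathbb Z$ and using \eqref{modY}, we get (d).
\end{proof}

Covering dyadic shells with balls of radius $\eta$, we deduce from (a) that for $0\le s<3$ and all $x$,
\begin{equation}\label{rows}
\frac1n\sum_k\frac{\lan{Y^k}^9}{(\eta+|x-Y^k|)^s}\le C_s,\qquad\frac1n\sum_k\frac\eta{(\eta+|x-Y^k|)^4}\le C .
\end{equation}

\begin{lem}\label{occY}
Let $i\ne k$, $p\ge2$ and $r\in(0,1/2]$, and let $w$ be $\cF_s$-measurable with $|w|\le1$. Then $J=\int_s^T(r^2+|Y^{ik}_t+w|^2)^{-1}dt$ satisfies $\|J\|_p\le C_p\log(1/r)$. Moreover, $\int_0^T|Y^{ik}_t|^{-2}dt$ has moments of all orders.
\end{lem}

\begin{proof}
Let $\psi(z)=\frac12\log(r^2+|z|^2)$. For $\Gamma\ge0$,
\[
\Gamma:\nabla^2\psi(z)\ge(\Tr\Gamma-2|\Gamma|)/(r^2+|z|^2).
\]
Let $\Theta=\sup_t(\lan{Y^i_t}+\lan{Y^k_t})$. It\^o's formula for $\psi(Y^{ik}+w)$ and Lemma \ref{ell} give
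\[
c\,\Theta^{-3}J\le C\log(1/r)+C\Theta+C\Theta^3\sqrt J+|M_T|,
\]
where $M$ is a martingale with $\lan M_T\le C\Theta^3J$. Thus $J\le C\Theta^{12}(\log(1/r)+|M_T|)$. The H\"older and BDG inequalities yield
\[
\|J\|_p\le C\log(1/r)+C\|M_T\|_{3p/2}\le C\log(1/r)+C\|J\|_p^{1/2}.
\]
Since $J$ is bounded, the first claim follows.

Next, $V_r=r^{-2}\int_0^T\one_{|Y^{ik}_t|\le r}dt$ satisfies $\|V_r\|_{2p}\le C\log(1/r)$, and $\|V_r\|_1\le Cr$ since $f$ is bounded. By interpolation, $\|V_r\|_p$ is summable over dyadic $r$.
\end{proof}

\begin{lem}\label{heat}
Let $\gamma<0$. There is $\theta_0>0$ with the following property. If $t-s\in[h,2h]$ and $\lan x\le n^{\theta_0}$, then the law of $Y^i_t$ given $Y^i_s=x$ is at total variation distance $O(n^{-q})$, for every $q$, from a density $\pi$ such that
\[
|\pi|\le C\lan x^Ch^{-3/2},\qquad|\nabla\pi|\le C\lan x^Ch^{-2}.
\]
\end{lem}

\begin{proof}
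Put $u=t-s$ and $\Lambda=(u\,a(x,f_s))^{1/2}$. We have $|a(z)-a(z')|\le C|z-z'|(|z|^{\gamma+1}+|z'|^{\gamma+1})$. H\"older's inequality with exponents $4$ and $4/3$ therefore gives, for $s'\in[s,t]$,
\[
|a(x,f_{s'})-a(x,f_s)|\le\E|a(x-Y^i_{s'})-a(x-Y^i_s)|\le C\lan x^C\sqrt u.
\]
Let $\tilde a$ and $\tilde b$ be the diffusion matrix and the drift of $\Lambda^{-1}(Y^i_{s+uv}-x)$, $v\in[0,1]$. By Lemma \ref{ell}, on the ball of radius $u^{-1/4}$, the norms of $\tilde a-I$ in $W^{2,\infty}$ and of $\tilde b$ in $W^{1,\infty}$ are at most $C\lan x^Cu^{1/4}$. This is small if $\theta_0$ is small.

Multiply $\tilde a-I$ and $\tilde b$ by a smooth cutoff equal to $1$ on the ball of half that radius. With probability at least $1-Ce^{-cu^{-1/2}}$, the modified diffusion stays in the latter ball, where it coincides with the original one. Now consider a uniformly elliptic diffusion whose coefficients are measurable in time and bounded in space in $W^{2,\infty}$ and $W^{1,\infty}$ respectively. By \cite[Theorem 1.2]{MPZ}, its density at time $1$ is bounded, together with its gradient, in terms of these bounds only. It remains to undo the scaling.
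\end{proof}

\begin{lem}\label{fluct}
The process
\[
F^i_t=\int_0^t[a_\eta^{1/2}(Y^i_s,\nu_s)-a^{1/2}(Y^i_s,f_s)]dB^i_s+\int_0^t[b_\eta(Y^i_s,\nu_s)-b(Y^i_s,f_s)]ds
\]
satisfies $\|\sup_{[0,T]}|F^i|\|_p\le C_pn^{-1/2}$ for all $p$. Its oscillation on each window is $\prec n^{-0.52}$.
\end{lem}

\begin{proof}
Let $p>2$. By Lemmas \ref{ell} and \ref{mat}-(i), the first integrand is bounded by $C\lan{Y^i}^{3/2}|a_\eta(Y^i,\nu)-a(Y^i,f)|$. For $k\ne i$, we have $\E|a_\eta(x-Y^k_s)|^p\le C\lan x^{3p}\eta^{2-p}$, also for $p=2$, and $\eta^{-1}\le\sqrt n$. By Rosenthal's inequality given $Y^i_s$ and by \eqref{bias}, this integrand is $O(n^{-1/2})$ in $L^p$. The BDG inequality gives both claims for the stochastic integral, since $\sqrt{h/n}\le Cn^{-0.52}$.

For the drift, we apply Lemma \ref{bv} given $Y^i$ to $\xi_k=\int b_\eta(Y^{ik}_s)ds$, $k\ne i$. By \eqref{bias}, the conditional mean of $b_\eta(Y^i,\nu)$ differs from $b(Y^i,f)$ by at most $C\eta^2+C\lan{Y^i}^3/n$. By Lemma \ref{occY}, the total variations $V_k$ of the $\xi_k$ have bounded moments of all orders. This gives the first claim. On a window, $V_k\prec1$ and $\sum_kV_k\prec nh$ by \eqref{rows}. So $\sum_kV_k^2\prec nh$, which gives the second claim.
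\end{proof}

\section{The far field}\label{s4}

Put $\Delta^i=X^i-Y^i$ and fix an integer $K\geq 3$, on which the constants may depend. Let $\tau_1$ be the first time at which one of the properties (a)--(d) of Lemma \ref{good} fails. Let $\tau_2$ be the first time $t$ such that $|\Delta^i_t-\Delta^i_{jh}|\ge\zeta$ for some $i$ and some $j$ with $t\in W_j$. Set $\tau=\min(T,\tau_1,\tau_2)$. Then
\begin{equation}\label{small}
\max_i\sup_{t\le\tau}|\Delta^i_t|\le\zeta T/h\le Cn^{-0.47}\ll\ell\ll\eta .
\end{equation}
\emph{In this section and the next one, all statements about $X$ concern times $t<\tau$, and all integrals involving $X$ are stopped at $\tau$.} By (b) and \eqref{small}, Lemma \ref{ell} applies to $\mu_t$, even after the removal of $K$ particles.

We define
\begin{gather*}
\Sigma^i=a_\eta^{1/2}(X^i,\mu)-a_\eta^{1/2}(Y^i,\nu),\qquad\beta^i=b_\eta(X^i,\mu)-b_\eta(Y^i,\nu),\\
H^i_t=X^i_t-X^i_0-\int_0^ta_\eta^{1/2}(X^i_s,\mu_s)dB^i_s-\int_0^tb_\eta(X^i_s,\mu_s)ds,
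\end{gather*}
so that
\begin{equation}\label{dec}
\Delta^i_t=\int_0^t\Sigma^i_sdB^i_s+\int_0^t\beta^i_sds+F^i_t+H^i_t .
\end{equation}
For $u=(u^i)_{i\le n}$ we write $|u|_p=(\frac1n\sum_i|u^i|^p)^{1/p}$.

\begin{lem}\label{lip}
If $\gamma\le0$, then $|\Sigma|_p+|\beta|_p\le C_p|\Delta|_p$ for all $p\in[2,\infty)$. If $\gamma>0$, then with $m^2=\frac1n\sum_k\lan{Y^k}^2|\Delta^k|^2$,
\[
|\Sigma^i|\le C\lan{Y^i}^{\gamma/2}(|\Delta^i|+m),\qquad|\beta^i|\le C\lan{Y^i}^\gamma(|\Delta^i|+m).
\]
\end{lem}

\begin{proof}
We use Schur's test: a nonnegative matrix with bounded row and column sums is bounded on every $\ell^p$. Write $\Delta^{ik}=\Delta^i-\Delta^k$.

\emph{Step 1.} By Lemma \ref{mat}-(iii), \eqref{coef} and \eqref{small},
\[
|\Sigma^i|^2\le\frac Cn\sum_k(\eta+|Y^{ik}|)^\gamma|\Delta^{ik}|^2,\qquad|\beta^i|\le\frac Cn\sum_k(\eta+|Y^{ik}|)^\gamma|\Delta^{ik}| .
\]
If $-3<\gamma\le0$, we conclude by \eqref{rows}. If $\gamma>0$, we use $(\eta+|Y^{ik}|)^\gamma\le C\lan{Y^i}^\gamma\lan{Y^k}$ and (a). From now on $\gamma=-3$.

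\emph{Step 2.} By Lemmas \ref{ell} and \ref{mat}-(i),
\[
|\Sigma^i|\le\frac Cn\sum_k\lan{Y^i}^{3/2}(\eta+|Y^{ik}|)^{-2}|\Delta^{ik}|.
\]
The column sums of this kernel are bounded by \eqref{rows}. So are its row sums, because $\lan x^{3/2}(\eta+|x-y|)^{-2}\le C+C\lan y^{3/2}(\eta+|x-y|)^{-2}$.

\emph{Step 3.} Let $G(z)=\eta(\eta+|z|)^{-4}$. Since $|\nabla^2b_\eta(z)|\le C(\eta+|z|)^{-4}$,
\[
\beta^i=\nabla b_\eta(Y^i,\nu)\Delta^i-u^i+O\Big(\frac1n\sum_kG(Y^{ik})|\Delta^{ik}|\Big),\qquad u^i=\frac1n\sum_k\nabla b_\eta(Y^{ik})\Delta^k .
\]
The first term is controlled by (c) and the last one by \eqref{rows}.

Let $\phi$ be the uniform density on $B(0,\eta)$ and $v=\frac1n\sum_k\Delta^k\phi(\cdot-Y^k)$. By (a), $\nu*\phi\le C$. Jensen's inequality then gives $\|v\|_{L^p}\le C|\Delta|_p$. The radial field $b_\eta$ equals $\nabla(2/|\cdot|)*\varrho$, where $\varrho=-\dv b_\eta/(8\pi)$ is supported in $B(0,\eta)$ and $\|\varrho\|_{L^1}\le C$. By the Calder\'on--Zygmund inequality, $\|\nabla b_\eta*v\|_{L^p}\le C_p|\Delta|_p$. Finally, for $x\in B(Y^i,\eta)$,
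\[
|u^i-(\nabla b_\eta*v)(x)|\le\frac Cn\sum_kG(Y^{ik})|\Delta^k| .
\]
We take $p$-th powers, average over $x\in B(Y^i,\eta)$ and over $i$, and use $\nu*\phi\le C$ and \eqref{rows}. This gives $|u|_p\le C_p|\Delta|_p$.
\end{proof}

\begin{lem}\label{brack}
We have $H^i_t=M^i_t+\int_0^t(b_\e-b_\eta)(X^i_s,\mu_s)ds$, where $M^i$ is a local martingale. If $\gamma\ge0$, then $H^i=M^i$ and $\frac d{dt}\lan{M^i}\le C\lan{Y^i}^6/n$. If $\gamma<0$, then
\[
\frac{d\lan{M^i}}{dt}\le\frac{C\lan{Y^i}^6}n+C\lan{Y^i}^3\Big(\frac1n\sum_{k\,:\,0<|X^{ik}|\le\eta}\frac1{|X^{ik}|}\Big)^2 .
\]
\end{lem}

\begin{proof}
For \eqref{N}, $dM^i=(a_\e^{1/2}-a_\eta^{1/2})(X^i,\mu)dB^i$. This vanishes if $\gamma\ge0$. Otherwise, by Lemmas \ref{ell} and \ref{mat}-(i), its bracket is bounded by the last term.

For \eqref{K}, one has to add the $i$-th component of $(\mathbf S-\mathbf D^{1/2})dB$. Since $|\sqrt{1-x}-1|\le|x|$ for $x\le1$,
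\[
(\mathbf S-\mathbf D^{1/2})(\mathbf S-\mathbf D^{1/2})^*\le\mathbf D^{1/2}\mathbf Q^2\mathbf D^{1/2}=\mathbf N\mathbf D^{-1}\mathbf N .
\]
By Lemma \ref{ell}, the trace of the $i$-th diagonal block is at most $Cn^{-2}\sum_k\lan{Y^k}^3|a_\e(X^{ik})|^2$. If $|X^{ik}|>\eta$ or $\gamma\ge0$, then
\[
|a_\e(X^{ik})|^2\le C(\eta+|Y^{ik}|)^{-2}+C\lan{Y^i}^6\lan{Y^k}^6,
\]
and these indices contribute at most $C\lan{Y^i}^6/n$ by \eqref{rows}. For the other ones, $\lan{Y^k}\le C\lan{Y^i}$ and $|a_\e(X^{ik})|\le C|X^{ik}|^{-1}$.
\end{proof}

\section{On soft potentials}\label{s5}

The aim of this section is the following estimate.

\begin{prop}\label{near}
For all $p$, $\|\sup_{[0,\tau]}|H^i|\|_p\le C_pn^{-1/2}$. The oscillation of $H^i_{\cdot\wedge\tau}$ on each window is $\prec n^{-0.52}$.
\end{prop}

For $\gamma\ge0$ this follows from Lemma \ref{brack} and the BDG inequality, so we assume $\gamma<0$. We will show that a close encounter changes $H^i$ by about $1/n$, however many particles take part in it, and then count the encounters.

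\subsection{Clusters}
For $S\subset\{1,\dots,n\}$ with $|S|=m<K$, let $\bar X_S$ be the barycenter of $(X^i)_{i\in S}$. Put $u_i=X^i-\bar X_S$ and
\[
U_S=\sum_{i\in S}|u_i|^2,\qquad d_S=\min_{i\in S,\,k\notin S}|X^{ik}|,\qquad d_i=d_{\{i\}} .
\]
By Lemma \ref{good} and \eqref{small}, for $r\ge n^{-1/3}$, the number of particles within distance $r$ of $X^i$ is $\prec nr^3$. Summing over dyadic shells, we get for $i\in S$, $s\in\{1,2\}$ and $r\le1$,
\begin{equation}\label{sums}
\frac1n\sum_{k\notin S,\ |X^{ik}|\le r}|X^{ik}|^{-s}\prec r^{3-s}+\frac1{n\,d_S^s}.
\end{equation}

Let $b_i^S=\frac1n\sum_{k\notin S}b_\e(X^{ik})$. Since $b_\e$ and $\sigma_\e$ are odd, $z\cdot b_\e(z)=-\Tr a_\e(z)$ and $\sigma_\e^*(z)z=0$, It\^o's formula gives
\begin{equation}\label{cluster}
\begin{aligned}
d\bar X_S&=\frac1m\sum_{i\in S}(dN^i+b_i^Sdt),\\
dU_S&=2\sum_{i\in S}u_i\cdot(dN^i+b_i^Sdt)+\Big[\Big(1-\frac1m\Big)\sum_{i\in S}\Tr\Gamma_i-E_S\Big]dt .
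\end{aligned}
\end{equation}
Here the $N^i$, $i\in S$, are mutually orthogonal local martingales with matrix brackets $\Gamma_idt$. For \eqref{K}, the interactions inside $S$ cancel exactly, so that $\Gamma_i=\frac1n\sum_{k\notin S}a_\e(X^{ik})$ and $E_S=0$. For \eqref{N}, $\Gamma_i=a_\e(X^i,\mu)$ and $E_S=\frac1n\sum_{i,k\in S}\Tr a_\e(X^{ik})$; in that case our assumption on $\e$ ensures that $|a_\e(z)|\le Cn^{1-c_0}$ for $|z|\le2$.

In both cases, by \eqref{sums} and Lemma \ref{ell}, as long as $U_S\le1$ and $d_S\ge1/n$,
\begin{equation}\label{cbounds}
|\Gamma_i|\prec1,\quad|b_i^S|\prec1+\frac1{nd_S^2},\quad0\le E_S\le Cn^{-c_0},\quad\Tr\Gamma_i-2|\Gamma_i|\ge c\lan{Y^i}^{-3}.
\end{equation}
There are only polynomially many such sets $S$. So \eqref{mart} and \eqref{cbounds} may be used for all of them at once, and thus for a random one.

\begin{lem}\label{modX}
For $s\in[0,T]$ and $D\in[1/n,1]$, $\ \sup\{|X^i_t-X^i_s|:s\le t\le(s+D^2)\wedge\tau\}\prec D$.
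\end{lem}

\begin{proof}
If $D\ge\ell$, this follows from \eqref{modY} and \eqref{small}. Let $D<\ell$, and work on $\{s<\tau\}$ during the time interval of the statement. By (d), the ball $B(X^i_s,n^{-2/5}/2)$ contains fewer than $K$ particles at time $s$. Hence it contains an empty annulus of width $n^{-2/5}/(2K)$ centered at $X^i_s$. Let $G$ be the set of particles enclosed by this annulus. By the case $D=\ell$, w.o.p.\ $d_G\ge n^{-2/5}/(4K)\geq D$ and $U_G\le1$ throughout.

Fix $\theta>0$ small and put $L_j=n^{j\theta}D$. There is $1\leq j\le K^2$ such that no distance between two particles of $G$ at time $s$ lies in $(L_j,L_{j+1}]$. Being within distance $L_j$ at time $s$ is then an equivalence relation on $G$.

Until some particle of $G$ has moved by $L_{j+1}/4$, every class $S$ satisfies $d_S\ge D$. Up to that time, \eqref{cluster}, \eqref{cbounds} and \eqref{mart} give
\[
|\bar X_S(t)-\bar X_S(s)|\prec D+D^2+1/n\le3D,\qquad\sup U_S\prec L_j^2+D\sup U_S^{1/2}.
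\]
So $\sup U_S^{1/2}\prec L_j$, and the displacement of each particle of $G$ is $\prec L_j$. W.o.p.\ it therefore never reaches $L_{j+1}/4\le n^{(K^2+1)\theta}D$. Since $\theta$ is arbitrary, the proof is complete.
\end{proof}

\begin{lem}\label{occX}
Let $I$ be an interval of length at most $\ell^2$. For $r\ge1/n$, the set $\{t\in I:t<\tau,\ d_i(t)\le r\}$ has measure $\prec r^2$. Consequently,
\[
\int_{I\cap[0,\tau)}(d_i(t)+1/n)^{-2}dt\prec1 .
\]
\end{lem}

\begin{proof}
Let $\mathcal N_t(r)$ be the number of particles within distance $r$ of $X^i_t$, including $i$. Let $T_m(r)$ be the measure of $\{t\in I:t<\tau,\ \mathcal N_t(r)\ge m\}$, and $\Lambda_m(r)=1+T_m(r)/r^2$. We show by downward induction on $m\in\{2,\dots,K\}$ that $\Lambda_m(r)\prec1$ for $r\ge1/n$. The case $m=2$ is the first claim, and the second one follows by summing over dyadic $r$.

For $r\ge\ell$ we have $\Lambda_m(r)\le2$. For $r\le\ell$ we have $T_K(r)=0$ by (d). So let $2\le m<K$ and $r\in[1/n,\ell]$. Fix $\theta>0$ small, and put $D=n^\theta r$ and $\lambda=n^{\theta^2}$.

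\emph{Step 1.} Cut $I$ into consecutive intervals of length $(D/\lambda)^2$, the last one being possibly shorter. By Lemma \ref{modX}, w.o.p.\ no particle moves by more than $D/10$ from its position at the start of any of them. Call such an interval \emph{busy} if $\mathcal N_t(r)\ge m$ at one of its times. Then $\mathcal N_t(D)\ge m$ throughout the interval, so there are at most $1+\lambda^2T_m(D)/D^2$ busy intervals.

Let $s$ be the start of a busy interval. If $\mathcal N_s(4D)>m$, then $\mathcal N_t(5D)>m$ throughout the interval. All such intervals together contribute at most $T_{m+1}(5D)$ to $T_m(r)$.

\emph{Step 2.} Otherwise, the set $S$ of particles within distance $D$ of $X^i_s$ has exactly $m$ elements. Throughout the interval, $d_S\ge2D$ and $U_S\le CD^2$, and $\mathcal N_t(r)\ge m$ implies $U_S\le Cr^2$.

Since $\sum_{k\in S}u_k=0$, we have $|u_k|^2\le(1-1/m)U_S$. So the bracket of $U_S$ grows at rate at most $4(1-1/m)U_S\sum_{k\in S}|\Gamma_k|$. By \eqref{cluster}, the drift of $\log(r^2+U_S)$ is at least
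\[
\frac1{r^2+U_S}\Big[\Big(1-\frac1m\Big)\sum_{k\in S}(\Tr\Gamma_k-2|\Gamma_k|)-E_S-CD\max_{k\in S}|b_k^S|\Big].
\]
By \eqref{cbounds}, the last two terms are $\prec n^{-c_0}+D+n^{-\theta}$. Hence, for every $\theta'>0$, the expression in square brackets exceeds $n^{-\theta'}$ w.o.p.

Let $J$ be the integral of $(r^2+U_S)^{-1}$ over our interval. The martingale part of $\log(r^2+U_S)$ has bracket $\prec J$, and $|\log(r^2+U_S)|\le C\log n$. By \eqref{mart}, $J\prec1+\sqrt J$, so that $J\prec1$. The interval thus contributes $\prec r^2$ to $T_m(r)$.

\emph{Step 3.} We have shown that w.o.p.\ $T_m(r)\le\lambda r^2(1+\lambda^2T_m(D)/D^2)+T_{m+1}(5D)$, whence
\[
\Lambda_m(r)\le2\lambda^3\Lambda_m(n^\theta r)+25n^{2\theta}\Lambda_{m+1}(5n^\theta r).
\]
After at most $1/\theta$ iterations the radius exceeds $\ell$. As $\lambda^{3/\theta}=n^{3\theta}$, the induction hypothesis gives $\Lambda_m(r)\prec n^{5\theta}$. Since $\theta$ is arbitrary, $\Lambda_m(r)\prec1$.
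\end{proof}

\subsection{Averaging over a window}
Put $\e'=\max(\e,\zeta)$, $\hat a=a_{\e'}-a_\eta$ and $\hat b=b_{\e'}-b_\eta=\dv\hat a$. Cut each window into \emph{blocks} of equal length, between $\ell^2/2$ and $\ell^2$. For a given $i$, call a block \emph{active} if $d_i(t)\le\zeta$ at one of its times $t<\tau$.

\begin{lem}\label{delay}
In each window $W_j$, the number of active blocks is $\prec n^{0.45}$, and the oscillation of $\int_0^{t\wedge\tau}\hat b(X^i_v,\mu_v)dv$ is $\prec n^{-0.55}$.
\end{lem}

\begin{proof}
Let $s=\max(j-1,0)h$. For $t\in W_j$ and $k\ne i$, set
\[
Z^k_t=Y^{ik}_t+\Delta^i_{s\wedge\tau}-\Delta^k_{s\wedge\tau},\qquad g(z)=\zeta(\zeta+|z|)^{-3}\one_{|z|\le2\eta}.
\]

\emph{Step 1.} By the definition of $\tau_2$, $|X^{ik}_t-Z^k_t|\le4\zeta$ for $t\in W_j$, $t<\tau$. By \eqref{coef}, it follows that $|\hat b(X^{ik}_t)-\hat b(Z^k_t)|\le Cg(Z^k_t)$.

In an active block, some $|Z^k|$ is at most $5\zeta$ at some time. By \eqref{modY}, it stays $\prec\zeta$ on a subinterval of the block of length $\zeta^2$. Hence the number of active blocks is $\prec\sum_k\int_{W_j}g(Z^k_t)dt$. It is thus enough to prove that, for $G=g$ and for $G=\hat b$,
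\begin{equation}\label{goal}
\sup_{t\in W_j}\Big|\frac1n\sum_{k\ne i}\int_{jh}^tG(Z^k_v)dv\Big|\prec n^{-0.55}.
\end{equation}
Here no stopping is involved.

\emph{Step 2.} Let $\cG=\cF_s\vee\sigma(Y^i)$ if $j\ge1$, and $\cG=\sigma(Y^i)$ if $j=0$. Given $\cG$, the processes $Z^k$ are independent. Since $|G(z)|\le C(\zeta^2+|z|^2)^{-1}$, Lemma \ref{occY} shows that $V_k=\int_{W_j}|G(Z^k_v)|dv\prec1$.

Moreover $V_k=0$ unless $\inf_{W_j}|Y^{ik}|\le3\eta$. Cutting $W_j$ into intervals of length $\eta^2$ and using \eqref{modY} and Lemma \ref{good}, we see that the number of such $k$ is $\prec\eta^{-2}n\eta^3=n\eta$. By Lemma \ref{bv}, replacing $G(Z^k_v)$ by $\E[G(Z^k_v)|\cG]$ in \eqref{goal} produces an error $\prec\sqrt{\eta/n}=n^{-0.65}$.

\emph{Step 3.} We have $\|g\|_{L^1}\le C\zeta\log n$ and $\|\hat a\|_{L^1}\le C\eta^2$. If $j=0$, the conditional expectations are $g(Y^i_v,f_v)\prec\zeta$ and $\hat b(Y^i_v,f_v)=O(\eta^2)$, by \eqref{bias}. Since $h\zeta\le Cn^{-0.55}$, this gives \eqref{goal}.

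Let now $j\ge1$, so that $v-s\in[h,2h]$, and fix $\theta>0$. W.o.p., $G(Z^k)$ vanishes on $W_j$ for all $k$ such that $|Y^{ik}_s|>n^\theta\sqrt h$. By Markov's inequality, the conditional expectations of these terms contribute $\prec1/n$. The number of other indices is $\prec n^{1+3\theta}h^{3/2}$. For each of them, Lemma \ref{heat}, with an integration by parts in the case of $\hat b$, gives
\[
\sup_{v\in W_j}\E[g(Z^k_v)|\cG]\prec h^{-3/2}\zeta,\qquad\sup_{v\in W_j}|\E[\hat b(Z^k_v)|\cG]|\prec h^{-2}\eta^2 .
\]
As $\theta$ is arbitrary, the contribution to \eqref{goal} is $\prec h\zeta+h^{1/2}\eta^2\le Cn^{-0.55}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{near}]
Cut each block into \emph{cells} of equal length, between $n^{-2}/2$ and $n^{-2}$. Let $\chi=1$ on the cells which start before $\tau$ with $d_i\le n^{-0.999}$, and $\chi=0$ elsewhere. This process is predictable. By Lemma \ref{modX}, w.o.p.\ $d_i\le2n^{-0.999}$ when $\chi=1$, and $d_i\ge1/n$ when $\chi=0$. We write $H^i=\tilde M+H'$, with $\tilde M=\int(1-\chi)dM^i$ and
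\[
H'=\int\chi\,dH^i+\int(1-\chi)(b_\e-b_{\e'})(X^i,\mu)dt+\int(1-\chi)\hat b(X^i,\mu)dt .
\]

\emph{Step 1.} We bound the oscillation of $H'$ on a window. Cells with $\chi=1$ lie in active blocks, and by Lemma \ref{occX} each block contains $\prec n^{0.002}$ of them. By Lemma \ref{delay}, the window contains $\prec n^{0.452}$ of them. On each cell the oscillation of $H^i$ is $\prec1/n$. This follows from the definition of $H^i$, Lemma \ref{modX}, and the bound $|a_\eta(X^i,\mu)|+|b_\eta(X^i,\mu)|\prec1$, which comes from \eqref{rows}. So the first term of $H'$ has oscillation $\prec n^{-0.548}$.

The function $b_\e-b_{\e'}$ vanishes outside $B(0,\zeta)$. By (d), the second integrand is $\prec n^{-1}(d_i+1/n)^{-2}\one_{d_i\le\zeta}$. By Lemmas \ref{occX} and \ref{delay}, its integral over the window is $\prec n^{-1}n^{0.45}$.

For the third term, Lemma \ref{delay} applies once the factor $1-\chi$ is removed. Since $|\hat b(X^i,\mu)|\le C\zeta^{-2}$, removing it costs $\prec n^{0.452}n^{-2}\zeta^{-2}=n^{-0.528}$, which is not yet enough. But Lemma \ref{good} shows, as for \eqref{sums}, that $|\hat b(X^i,\mu)|\prec1+n^{-1}\zeta^{-2}\le2n^{0.02}$, so the cost is in fact $\prec n^{-1}$.

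Altogether, the oscillation of $H'$ on a window is $\prec n^{-0.548}$. Summing over the windows, $\sup|H'|\prec n^{-0.508}$.

\emph{Step 2.} By Lemma \ref{brack} and \eqref{sums},
\[
\frac{d\lan{\tilde M}}{dt}\le\frac{C\lan{Y^i}^6}n+R_t,\qquad R_t\prec\eta^4+\frac1{n^2(d_i+1/n)^2}.
\]
There are $O(n^{0.9})$ blocks, so $\int_0^\tau R_tdt\prec n^{-1.1}$ by Lemma \ref{occX}. By \eqref{mart}, the oscillation of $\tilde M$ on a window is $\prec(h/n+n^{-1.1})^{1/2}\le Cn^{-0.52}$. This proves the second claim.

Moreover, w.o.p.\ $\lan{\tilde M}_t<Cn^{-1}(1+\int_0^t\lan{Y^i_s}^6ds)$ for all $t$. We stop $\tilde M$ at the first time this fails and use the BDG inequality. This shows that w.o.p.\ $\sup|H^i|$ is bounded by a variable whose $L^p$ norm is $O(n^{-1/2})$. The exceptional event is harmless: by \eqref{dec}, \eqref{small} and Lemmas \ref{fluct} and \ref{lip}, the moments of $\sup_{[0,\tau]}|H^i|$ are polynomially bounded in $n$.
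\end{proof}

\section{Convergence proofs}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Put $R^i=F^i+H^i$. By Lemma \ref{fluct} and Proposition \ref{near}, $\|\sup_{[0,\tau]}|R^i|\|_p\le C_pn^{-1/2}$. We first show that for all $p\ge2$,
\begin{equation}\label{stopped}
\frac1n\sum_i\E\Big[\sup_{[0,\tau]}|\Delta^i|^p\Big]\le C_pn^{-p/2}.
\end{equation}

\emph{Step 1: the case $\gamma\le0$.} Let $u(t)=\frac1n\sum_i\E[\sup_{[0,t\wedge\tau]}|\Delta^i|^p]$. By \eqref{dec}, the BDG inequality and Lemma \ref{lip}, $u(t)\le C\int_0^tu(s)ds+Cn^{-p/2}$. Gronwall's lemma gives \eqref{stopped}.

\emph{Step 2: the case $\gamma>0$.} Let $p\ge4$, $Q^i=\Delta^i-R^i$ and $w^i_t=\exp(-L\int_0^t\lan{Y^i_s}^\gamma ds)$. By Lemma \ref{lip} and Young's inequality, if $L=L(p)$ is large enough, the drift of $w^i|Q^i|^p$ before $\tau$ is at most $C\lan{Y^i}^\gamma(|R^i|^p+m^p)$.

By (A3) and Jensen's inequality, the i.i.d.\ variables $\sup_t\lan{Y^k_t}^p/w^k_t$ have moments of all orders. So for some constant $C_1$, w.o.p.\ $\frac1n\sum_k\lan{Y^k_t}^p/w^k_t\le C_1$ for all $t\le T$. Let $\tau'$ be the minimum of $\tau$ and of the first time this fails. Before $\tau'$, H\"older's inequality gives
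\[
m^p\le\frac Cn\sum_k\big(w^k|Q^k|^p+\lan{Y^k}^p|R^k|^p\big).
\]
Using (a) and Gronwall's lemma, we get $\frac1n\sum_i\E[(w^i|Q^i|^p)_{t\wedge\tau'}]\le Cn^{-p/2}$.

Now $1/w^i_T$ has moments of all orders, $\tau'=\tau$ w.o.p., and $|\Delta^i|\le1$ up to $\tau$. By the Cauchy--Schwarz inequality, for every $q$,
\[
\frac1n\sum_i\E\big[\one_{t<\tau}\lan{Y^i_t}^q|\Delta^i_t|^{p/2}\big]\le Cn^{-p/4}.
\]
As $p$ is arbitrary, Lemma \ref{lip} gives $\E[\one_{t<\tau}(|\Sigma_t|_p^p+|\beta_t|_p^p)]\le C_pn^{-p/2}$ for all $p$. Then \eqref{stopped} follows from \eqref{dec} and the BDG inequality.

\emph{Step 3: the stopping time.} By \eqref{stopped}, $\max_i\sup_{[0,\tau]}|\Delta^i|\prec n^{-1/2}$. Lemma \ref{lip}, used with $p$ large if $\gamma\le0$, then gives $\max_i\sup_{t<\tau}(|\Sigma^i_t|+|\beta^i_t|)\prec n^{-1/2}$. By \eqref{dec}, \eqref{mart}, Lemma \ref{fluct} and Proposition \ref{near}, the oscillation of $\Delta^i_{\cdot\wedge\tau}$ on each window is $\prec n^{-0.52}$. Since $\zeta=n^{-0.51}$, we have $\tau_2>\tau$ w.o.p. By Lemma \ref{good},
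\begin{equation}\label{tau}
\Pp(\tau<T)\le C_Kn^{3-K/5}.
\end{equation}

\emph{Step 4: point (i).} Since $K$ is arbitrary, \eqref{stopped} and \eqref{tau} prove the claim for $\min(1,\mathcal E_i)$. To remove the truncation, by the Cauchy--Schwarz inequality, it suffices that each moment of $\sup_t|X_t|^2$ be polynomially bounded in $n$, where $|X|^2=\sum_i|X^i|^2$.

For \eqref{K}, $|X|^2$ is constant. For \eqref{N} with $\gamma\le0$, we have $|a_\e(z)|\le C(n+|z|^2)$. So $|X|^2$ is a local martingale whose bracket grows at rate at most $C(n+|X|^2)^2$, and the BDG inequality and Gronwall's lemma give $\E[\sup_t|X_t|^{2p}]\le C_pn^p$. These bounds also cover small values of $n$.

\emph{Step 5: point (ii).} By Lemma \ref{ell}, $\E|Y^1_t-Y^1_0|^2\ge ct-Ct^2$. Fix $t\le T$ for which this is positive, and let $\varphi(y)=\E[Y^1_t-Y^1_0\,|\,Y^1_0=y]$. The Landau equation conserves momentum and energy, so $\E[\varphi(X_0^1)]=0$ and
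\[
\E[X_0^1\cdot\varphi(X_0^1)]=-\tfrac12\E|Y^1_t-Y^1_0|^2<0 .
\]
Thus $\varphi(X_0^1)$ is centered, is not a.s.\ zero, and has a finite fourth moment. Comparing second and fourth moments, we find $\E|\frac1n\sum_i\varphi(X_0^i)|\ge cn^{-1/2}$.

Let $\bar X$ and $\bar Y$ be the barycenters of all the $X^i$ and of all the $Y^i$. Since $b_\e$ is odd, $\bar X_{\cdot\wedge\tau}-\bar X_0$ is a bounded martingale. Hence
\[
\frac1n\sum_i\varphi(X_0^i)=\E[\bar Y_t-\bar X_{t\wedge\tau}\,|\,\cF_0].
\]
Using \eqref{small}, and \eqref{tau} with $K=25$, we conclude that
\[
cn^{-1/2}\le\E|\bar Y_t-\bar Y_{t\wedge\tau}|+\frac1n\sum_i\E|\Delta^i_{t\wedge\tau}|\le\frac Cn+\frac1n\sum_i\E[\min(1,\mathcal E_i)].\qedhere
\]
\end{proof}

\section{Appendix}

The three inequalities below are taken respectively from \cite[Lemma 11]{F}, from Powers and St\o rmer \cite{PS}, and from Araki and Yamagami \cite{AY}.

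\begin{lem}\label{mat}
Let $A,A'$ be nonnegative symmetric matrices.

(i) If $A$ is invertible, $|A^{1/2}-A'^{1/2}|\le|A^{-1}|^{1/2}|A-A'|$.

(ii) $\|A^{1/2}-A'^{1/2}\|^2$ is at most the trace norm of $A-A'$.

(iii) If $A=\sum_k\sigma_k\sigma_k^*$ and $A'=\sum_k\sigma'_k\sigma_k'^*$, then $\|A^{1/2}-A'^{1/2}\|^2\le2\sum_k\|\sigma_k-\sigma'_k\|^2$.
\end{lem}

The last lemma is a routine chaining estimate.

\begin{lem}\label{bv}
Let $\xi_1,\dots,\xi_n$ be continuous processes on a compact interval, started from $0$, with total variations $V_k$. Assume that they are independent given a $\sigma$-field $\cG$. For $p>2$,
\[
\Big\|\sup_t\Big|\sum_k\big(\xi_k(t)-\E[\xi_k(t)|\cG]\big)\Big|\Big\|_p\le C_p\Big\|\Big(\sum_kV_k^2\Big)^{1/2}\Big\|_p .
\]
\end{lem}

\begin{proof}
By symmetrization given $\cG$, it suffices to bound $\Xi=\sum_k\epsilon_k\xi_k$, where the $\epsilon_k$ are independent random signs. Let $V_k(t)$ be the variation of $\xi_k$ up to time $t$, and $\omega(t)=\sum_kV_kV_k(t)$. For $s\le t$, we have $\sum_k|\xi_k(t)-\xi_k(s)|^2\le\omega(t)-\omega(s)$. By Khintchine's inequality, $\E_\epsilon|\Xi(t)-\Xi(s)|^p\le C_p(\omega(t)-\omega(s))^{p/2}$. Kolmogorov's criterion, with $\omega$ as time variable, gives $\E_\epsilon[\sup|\Xi|^p]\le C_p(\sum_kV_k^2)^{p/2}$.
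\end{proof}

\end{document}
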